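\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\g}{\mathsf{g}}
\newcommand{\ux}{\underline{x}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\la}{\lambda}
\newcommand{\ka}{\kappa}
\newcommand{\vep}{\varepsilon}
\newcommand{\TV}{d_{\mathrm{TV}}}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\erf}{erf}
\DeclareMathOperator{\dv}{div}

\title[Cutoff for the mean-field Coulomb gas]{Cutoff for the Langevin dynamics of the mean-field Coulomb gas in dimensions two and three}
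\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the overdamped Langevin dynamics of $N$ repulsive Coulomb charges on the torus $\T^d$, $d\in\{2,3\}$, in the mean-field scaling and at any fixed inverse temperature $\theta$. We prove that the unlabeled configuration has cutoff in total variation. From the worst initial configuration, it reaches the Gibbs measure at time $\frac{\log N}{2(4\pi^2+\theta)}$, within a window of order one. For independent initial positions, we also find the limiting profile. The curvature of this diffusion is unbounded below, so the known criteria for cutoff do not apply. The proof rests on an entropy production inequality for exchangeable laws whose constant is asymptotically the spectral gap of the linearized mean-field equation. We obtain it by revealing the particles one at a time.
\end{abstract}
\maketitle

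\section{Introduction}

\subsection{The problem}
Let $d\in\{2,3\}$ and $\T^d=\R^d/\Z^d$. Let $\g$ be the periodic Coulomb potential, defined by $-\Delta\g=\delta_0-1$ and $\int\g=0$. Given $\theta>0$, we are interested in the time that the system
\begin{equation}\label{eq:SDE}
dx_i^t=-\frac{\theta}{N}\sum_{j\neq i}\nabla\g(x_i^t-x_j^t)\,dt+\sqrt2\,dB_i^t,\qquad i\in\{1,\dots,N\},
\end{equation}
takes to reach equilibrium. The $B_i$ are independent Brownian motions, and $\ux_N=(x_1,\dots,x_N)$ belongs to the set $\Omega_N\subset(\T^d)^N$ of configurations of distinct points. The process has generator $\Lc=\Delta-\nabla U_N\cdot\nabla$ and is reversible for the \emph{Coulomb gas}
\begin{equation}\label{eq:Gibbs}
P_N=\frac{e^{-U_N}}{Z_N},\qquad U_N(\ux_N)=\frac{\theta}{N}\sum_{i<j}\g(x_i-x_j).
\end{equation}

The particles are identical, so the state of the gas is the unlabeled configuration, or equivalently the empirical measure $\mu_N=\frac1N\sum_i\delta_{x_i}$. Let $f_N^t$ be the law of $\ux_N^t$ averaged over all relabelings. Then $\TV(f_N^t,P_N)\in[0,1]$ is the total variation distance between the law of $\mu_N^t$ and its equilibrium law. Set
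\begin{equation}\label{eq:dN}
d_N(t)=\sup_{\ux_N^0\in\Omega_N}\TV(f_N^t,P_N).
\end{equation}
There is \emph{cutoff} at time $t_N$ if $d_N((1-\vep)t_N)\to1$ and $d_N((1+\vep)t_N)\to0$ for every $\vep\in(0,1)$.

Cutoff was discovered for card shuffles \cite{DS81,AD86} and has since been proved for many spin systems \cite{LLP10,LS13}. For diffusions with singular interactions, Boursier, Chafa\"i and Labb\'e \cite{BCL23} proved it for the Dyson--Ornstein--Uhlenbeck process, which is the Langevin dynamics of the log gas on the line. Chafa\"i and Fathi \cite{CF24} and Salez \cite{Sal25} then found general criteria for diffusions of nonnegative curvature. These results use the convexity of the energy, which for Coulomb and Riesz interactions is special to dimension one. When $d\geq2$, the Hessian of $U_N$ is unbounded below near every collision. To our knowledge, whether a Coulomb gas dynamics in dimension $d\geq 2$ has cutoff has remained open at every temperature.

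We answer this question for \eqref{eq:SDE} and every $\theta>0$, and we determine the mixing time up to an additive constant.

\subsection{Formal idea}\label{ssec:idea}
The mean-field equation associated with \eqref{eq:SDE} is
\begin{equation}\label{eq:MF}
\partial_t\mu=\Delta\mu+\theta\dv(\mu\nabla\g*\mu).
\end{equation}
Its linearization at $\mu=1$ damps the Fourier mode $m\neq0$ at rate $\ka_m(1+w_m)=\ka_m+\theta$, where
\[
\ka_m=4\pi^2|m|^2,\qquad w_m=\theta/\ka_m .
\]
The slowest rate, and the time at which a perturbation of size one decaying at this rate reaches the thermal level $N^{-1/2}$, are
\begin{equation}\label{eq:la}
\la=4\pi^2+\theta,\qquad t_N=\frac{\log N}{2\la}.
\end{equation}
The difficulty is to show that no symmetric observable relaxes later than $t_N$.

Let $H$ and $I$ be the relative entropy and relative Fisher information of $f_N^t$ with respect to $P_N$. We have $\frac{d}{dt}H=-I$, and $H=O(N)$ at time $1$. So we would like to prove $I\geq2\la H$, up to small errors. No logarithmic Sobolev inequality for $P_N$ on all functions can give this. Indeed, the first marginal of $P_N$ is uniform, so testing with a function of $x_1$ shows that the spectral gap of $\Lc$ is at most $4\pi^2<\la$. The symmetry of $f_N^t$ has to be used.

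To use it, let $r_k$ be the conditional density of $x_{k+1}$ given $x_1,\dots,x_k$. By symmetry, $r_k$ is also the conditional mean of the empirical measure of the last $N-k$ particles. It is therefore weakly close to $1$ once the gas is macroscopically close to equilibrium, unless $k$ is very near $N$. The Fisher information gives enough regularity to replace $\int r_k\log r_k$ by $\frac12\sum_{m\neq0}|\hat r_k(m)|^2$. The energy is quadratic as well, and completing a square gives
\[
H\approx\frac12\sum_{k}\sum_{m\neq0}\E|z_k(m)|^2,
\]
where $z_k(m)$ is the difference between $\hat r_k(m)$ and the value that it would have at equilibrium.

An integration by parts then shows that $\ka_m(1+w_m(1-\frac kN))z_k(m)$ is close to the conditional expectation of a Fourier coefficient of the score $\nabla\log(f_N^t/P_N)$. The factor $1+w_m(1-\frac kN)$ describes the screening by the particles that have not been revealed. Since
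\[
\frac1{\ka_m}\int_0^1\frac{d\rho}{(1+w_m\rho)^2}=\frac1{\ka_m+\theta}\leq\frac1\la,
\]
the inequalities of Jensen and Bessel give $H\leq I/2\la$, up to the errors in these approximations.

The singularity of $\g$ is handled at the level of one particle moving in the field of all the others. There, the one-sided bound $\Delta\g\leq1$ yields Sobolev estimates that do not depend on the positions of the other particles.

\subsection{Main results}
Throughout, $d\in\{2,3\}$ and $\theta>0$ are fixed, $N\geq2$, and $\la,t_N$ are given by \eqref{eq:la}. Our first result is the cutoff.

\begin{thm}\label{thm:cutoff}
There are $C,c>0$, depending only on $d$ and $\theta$, such that
\begin{align}
d_N(t_N+s)&\leq C\big(e^{-\la s}+N^{-c}\big)&&\text{for }s\geq0,\label{eq:upper}\\
d_N(t_N-s)&\geq1-Ce^{-\la s/2}&&\text{for }0\leq s\leq t_N.\label{eq:lower}
\end{align}
In particular, for each $\vep\in(0,1)$,
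\[
\inf\{t:d_N(t)\leq\vep\}=\frac{\log N}{2(4\pi^2+\theta)}+O(1)\qquad\text{as }N\to\infty.
\]
\end{thm}

The upper bound comes from the following entropy estimate. It makes no assumption on the initial energy or on the initial separation of the particles.

\begin{thm}\label{thm:entropy}
There are $C,c>0$, depending only on $d$ and $\theta$, such that for every initial law on $\Omega_N$ and every $t\geq1$,
\begin{equation}\label{eq:entropy}
\int f_N^t\log\frac{f_N^t}{P_N}\leq C\big(Ne^{-2\la t}+N^{-c}\big).
\end{equation}
\end{thm}

For independent initial positions, we can describe the transition inside the window.

\begin{thm}\label{thm:profile}
Let $\mu^0$ be a smooth, strictly positive probability density on $\T^d$, and let $\mu^t$ solve \eqref{eq:MF}. Then $A(\mu^0)=\lim_{t\to\infty}e^{\la t}\|\mu^t-1\|_{L^2}$ exists and is finite. If $f_N^0=(\mu^0)^{\otimes N}$, then for every $s\in\R$,
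\[
\lim_{N\to\infty}\TV\big(f_N^{t_N+s},P_N\big)=\erf\bigg(\frac{\sqrt\la\,A(\mu^0)}{4\sqrt2\,\pi}\,e^{-\la s}\bigg).
\]
\end{thm}

\begin{remark}
The results concern the unlabeled periodic gas, with $\theta$ independent of $N$. We do not treat the strongly coupled scaling $\theta\sim N^{2/d}$, which in the plane is that of the Ginibre ensemble, nor gases confined in $\R^d$. The restriction $d\leq3$ is used mainly through the fact that $\g$ lies in a Sobolev space $H^a$ with $a>0$.
\end{remark}

\subsection{Comparison with prior results}
The closest earlier cutoff theorem is that of \cite{BCL23}. There the cutoff time is set by the center of mass and does not depend on the interaction. In Theorem \ref{thm:cutoff}, the repulsion shortens the mixing time by the factor $4\pi^2/(4\pi^2+\theta)$.

For Coulomb gases in dimension $d\geq2$, Bolley, Chafa\"i and Fontbona \cite{BCF18} proved a Poincar\'e inequality in the plane for fixed $N$. Becker and Menegaki \cite{BM26} proved one that is uniform in $N$, for confined gases in $d\geq3$ at weak coupling. For regular interactions, uniform logarithmic Sobolev inequalities are given in \cite{GLWZ22}. Such inequalities bound the speed of convergence, but do not locate the mixing time.

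The modulated free energy method \cite{BJW19,CRS25,DGR26} compares $f_N^t$ with $(\mu^t)^{\otimes N}$, and its estimates are sharp when the initial law is close to a product. Rosenzweig and Serfaty \cite{RS25} showed that a modulated logarithmic Sobolev inequality makes the initial discrepancy decay exponentially, and verified this inequality in dimension one. Theorem \ref{thm:entropy} applies to arbitrary deterministic data and has the exact rate $2\la$. We use the modulated free energy only for Theorem \ref{thm:profile}, and only on a bounded time interval.

Several of our tools are borrowed. Decomposing the entropy by successive conditioning goes back to Lu and Yau \cite{LY93}, and conditional laws are central to Lacker's work on propagation of chaos \cite{Lac23}. The use of Fisher information to upgrade weak closeness to entropic closeness is due to Hauray and Mischler \cite{HM14}. The argument of Section \ref{ssec:sharp} is a discrete, interacting analogue of Lehec's proof of the Gaussian logarithmic Sobolev inequality \cite{Leh13}. A one-particle Poincar\'e inequality that is uniform in the positions of the poles is the main ingredient of \cite{BM26}, which also uses the ground-state transform, and Lemma \ref{lem:poinc} is a periodic counterpart of it. Lemma \ref{lem:comm} is a special case of the commutator estimates of \cite{Ser20,CRS25}. Lemma \ref{lem:apriori} combines the decay of R\'enyi divergences in \cite{VW19} with an ultracontractivity argument in the spirit of \cite{DS84}. The new ingredient is Proposition \ref{prop:sharp}.

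\subsection{Organization of article}
Section \ref{sec:pot} collects estimates on the potential, and Section \ref{sec:dyn} gives the basic properties of the dynamics. Section \ref{sec:one} studies the conditional law of one particle. Section \ref{sec:EEP} proves the entropy production inequalities. In Section \ref{sec:Gron}, we integrate them in time and prove the three theorems.

\subsection{Notation}
Positive constants $C,c$, and those implicit in $O(\cdot)$, depend only on $d$ and $\theta$ unless we say otherwise. Integrals without a measure are taken with respect to Lebesgue measure, and we identify measures with their densities. We write $e_m(x)=e^{-2\pi im\cdot x}$ and $\hat\nu(m)=\int e_m\,d\nu$. The norm of $L^p(\T^d)$ is $\|\cdot\|_p$, and
\[
\|u\|_*^2=\sum_{m\in\Z^d}(1+|m|^2)^{1/4}|\hat u(m)|^2,\qquad [u]^2=\iint\frac{|u(x)-u(y)|^2}{|x-y|^{d+1/2}}\,dx\,dy,
\]
where $|x-y|$ is the distance on $\T^d$. Thus $\|\cdot\|_*$ is the $H^{1/4}$ norm, and $[u]$ is comparable to $\|u-\int u\|_*$.

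For a probability density $f$ on a torus of any dimension, $\Ent(f)=\int f\log f\geq0$. Relative entropy is denoted by $H(\cdot\,|\,\cdot)$. If $f$ is a density on $\Omega_N$, then $\E_f$ and $\Pb_f$ denote expectation and probability under $f$, and
\begin{equation}\label{eq:HI}
H(f)=H(f\,|\,P_N)=\Ent(f)+\E_fU_N+\log Z_N,\qquad I(f)=\sum_{i=1}^N\E_f|v_i|^2,\qquad v_i=\nabla_{x_i}\log\frac f{P_N}.
\end{equation}
We call $f$ \emph{admissible} if it is symmetric, smooth and strictly positive on $\Omega_N$, and $I(f)<\infty$.

\section{Potential estimates}\label{sec:pot}

The function $\g$ is even, bounded below and smooth away from the origin, where it tends to $+\infty$. We have $\|\g\|_*<\infty$, because $\hat\g(m)=1/\ka_m$ for $m\neq 0$ and $d\leq3$. The bounds $|\nabla^k\g(x)|\leq C|x|^{2-d-k}$ for $k=1,2$ give
\begin{equation}\label{eq:gfacts}
\nabla\g\in L^{6/5},\qquad\|\nabla\g-\nabla\g(\cdot-y)\|_{6/5}\leq C|y|^{1/2}.
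\end{equation}
Let $\Gamma_t$ be the kernel of $e^{t\Delta}$ on $\T^d$, and set $\g_\tau=\Gamma_\tau*\g$.

\begin{lemma}\label{lem:smear}
For $\ux_N\in\Omega_N$ and $0<\tau\leq2$,
\begin{equation}\label{eq:smear}
\sum_{m\neq0}\hat\g_\tau(m)|\hat\mu_N(m)|^2+\frac1{N^2}\sum_{i\neq j}\int_0^\tau\Gamma_t(x_i-x_j)\,dt\leq\frac{2U_N}{\theta N}+\tau+\frac C{N\sqrt\tau}.
\end{equation}
Consequently,
\begin{equation}\label{eq:Ulower}
U_N\geq-CN^{1/3},\qquad0\leq\log Z_N\leq CN^{1/3},\qquad P_N\leq e^{CN^{1/3}}.
\end{equation}
\end{lemma}
\begin{proof}
Insert the identity $\g=\g_\tau+\int_0^\tau\Gamma_t\,dt-\tau$ into $U_N$, and add the diagonal terms $\g_\tau(0)\leq C\tau^{-1/2}$. This gives \eqref{eq:smear}. Its left side is nonnegative, so the choice $\tau=N^{-2/3}$ bounds $U_N$ from below. Since $\int U_N=0$, Jensen's inequality gives $Z_N\geq1$. The remaining bounds follow.
\end{proof}

Let $\varphi=(\varphi_1,\dots,\varphi_{2d})$ list the functions $\sqrt2\cos(2\pi x^l)$ and $\sqrt2\sin(2\pi x^l)$, $1\leq l\leq d$. The slowest modes of the gas are the components of
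\[
Y=\frac1{\sqrt N}\sum_{i=1}^N\varphi(x_i)\in\R^{2d}.
\]
They are approximate eigenfunctions of $\Lc$.

\begin{lemma}\label{lem:comm}
On $\Omega_N$, we have $|\Lc Y+\la Y|\leq CN^{-1/2}(U_N+CN^{1/3})$.
\end{lemma}
\begin{proof}
Fix $m_0$ with $|m_0|=1$. Then $\Lc\hat\mu_N(m_0)=-4\pi^2\hat\mu_N(m_0)-\theta T[\g]$, where
\[
T[\g]=\frac1{N^2}\sum_{i\neq j}\nabla e_{m_0}(x_i)\cdot\nabla\g(x_i-x_j).
\]
We must compare $T[\g]$ with $\hat\mu_N(m_0)$. Let $\tau=N^{-2/3}$. Symmetrizing in $(i,j)$ and using $|x||\nabla\Gamma_t(x)|\leq C\Gamma_{2t}(x)$, we get
\[
|T[\g]-T[\g_\tau]|\leq\frac C{N^2}\sum_{i\neq j}\int_0^{2\tau}\Gamma_t(x_i-x_j)\,dt.
\]
Since $\nabla\g_\tau(0)=0$, the diagonal may be included in $T[\g_\tau]$. In terms of the odd function $F(\xi)=|\xi|^{-2}(m_0\cdot\xi)e^{-4\pi^2\tau|\xi|^2}$,
\begin{align*}
T[\g_\tau]&=\sum_{m\neq0}F(m)\hat\mu_N(m)\hat\mu_N(m_0-m)\\
&=e^{-4\pi^2\tau}\hat\mu_N(m_0)+\frac12\sum_{m\neq0,m_0}\big(F(m)-F(m-m_0)\big)\hat\mu_N(m)\hat\mu_N(m_0-m).
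\end{align*}
We have $|\nabla F(\xi)|\leq C|\xi|^{-2}e^{-2\pi^2\tau|\xi|^2}$. Hence, for $|m|\geq3$,
\[
|F(m)-F(m-m_0)|\leq C\min\{\hat\g_{\tau/8}(m),\hat\g_{\tau/8}(m_0-m)\}.
\]
The same bound holds for the finitely many other $m\neq0,m_0$. Therefore
\[
|T[\g_\tau]-\hat\mu_N(m_0)|\leq C\tau+C\sum_{m\neq0}\hat\g_{\tau/8}(m)|\hat\mu_N(m)|^2.
\]
To conclude, apply \eqref{eq:smear} with $2\tau$ and with $\tau/8$.
\end{proof}

For $0\leq k\leq N$, define the potential of the first $k$ particles and its maximal size by
\begin{equation}\label{eq:hk}
h_k=\frac1N\sum_{j\leq k}\g(\cdot-x_j),\qquad X=\max_{0\leq k\leq N}\|h_k\|_*.
\end{equation}
Note that $X\leq\|\g\|_*$ and $|Y|^2\leq CNX^2$.

\begin{lemma}\label{lem:hk}
We have $\|\nabla h_k\|_{6/5}\leq C\|h_k\|_*^{1/3}$. For $\delta>0$, the set $\{X>\delta\}$ has Lebesgue measure at most $2e^{-cN\delta^2}$. For every probability density $f$ on $\Omega_N$,
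\begin{equation}\label{eq:Xent}
N\E_fX^2\leq C(1+\Ent(f)).
\end{equation}
\end{lemma}
\begin{proof}
Comparing $h_k$ with $\Gamma_{\ell^2}*h_k$ and using \eqref{eq:gfacts} gives $\|\nabla h_k\|_{6/5}\leq C\ell^{1/2}+C\ell^{-1}\|h_k\|_2$. Take $\ell=\|h_k\|_*^{2/3}$.

Under Lebesgue measure, $(Nh_k)_k$ is a martingale in the Hilbert space $H^{1/4}$ with increments of norm $\|\g\|_*$. The second claim, with $c=1/(2\|\g\|_*^2)$, is the maximal Azuma--Hoeffding inequality in Hilbert spaces \cite[Theorem 3.5]{Pin94}. It implies $\int e^{cNX^2/2}\leq C$, and \eqref{eq:Xent} follows from the entropy inequality $\E_f\Psi\leq\Ent(f)+\log\int e^\Psi$.
\end{proof}

\section{$N$-particle dynamics}\label{sec:dyn}

\begin{prop}\label{prop:dyn}
For each $\ux_N^0\in\Omega_N$, the system \eqref{eq:SDE} has a unique global strong solution, which stays in $\Omega_N$. For $t>0$, the function $u^t=f_N^t/P_N$ is smooth and strictly positive on $\Omega_N$, belongs to $L^2(P_N)$, and satisfies
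\begin{equation}\label{eq:diss}
\frac d{dt}\int(u^t)^2dP_N=-2\int|\nabla u^t|^2dP_N,\qquad H(f_N^t)+\int_T^tI(f_N^r)\,dr=H(f_N^T)\quad(0<T\leq t).
\end{equation}
\end{prop}
\begin{proof}
Collisions are excluded by the usual Lyapunov argument; compare \cite[Section 4]{RS23}. The function $U_N$ is bounded below and has compact sublevel sets in $\Omega_N$, and
\[
\Lc U_N=\theta(N-1)-|\nabla U_N|^2\leq\theta N.
\]
By It\^o's formula, the probability that $U_N$ reaches a large level $L$ before time $t$ is at most $L^{-1}(U_N(\ux_N^0)+\theta Nt+CN^{1/3})$. Hence the local solution is global.

The solution is the diffusion of the connected weighted manifold $(\Omega_N,P_N)$. Its heat kernel is smooth, strictly positive and square integrable in each variable, and it evolves under the self-adjoint semigroup of the Dirichlet form $\int|\nabla u|^2dP_N$ \cite[Chapters 7 and 8]{Gri09}. Since $u^t$ is a finite average of heat kernels, this gives its stated properties and the first identity. For the second, note that mass is conserved, so for $\vep>0$,
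\[
\frac d{dt}\int(u^t+\vep)\log(u^t+\vep)\,dP_N=-\int\frac{|\nabla u^t|^2}{u^t+\vep}\,dP_N.
\]
Integrate in time and let $\vep\to0$.
\end{proof}

Lemma \ref{lem:apriori} below bounds $\|u^t\|_{L^2(P_N)}$ uniformly in $\ux_N^0$ for each $t>0$. It follows that the proposition extends to arbitrary initial laws. In particular, $f_N^t$ is admissible for almost every $t>0$.

\section{One particle in the field of the others}\label{sec:one}

Fix distinct points $x_1,\dots,x_{N-1}$, which we call the poles, and set
\[
h=h_{N-1},\qquad W=\theta h,\qquad p=\frac{e^{-W}}{\int e^{-W}}.
\]
Thus $p$ is the conditional density of $x_N$ under $P_N$. Since $\int W=0$ and $W\geq-C$, we have $1\leq\int e^{-W}\leq C$ and $p\leq C$. Away from the poles, $\Delta W\leq\theta$. No constant in this section depends on $N$ or on the poles.

\begin{lemma}\label{lem:poinc}
Let $\phi$ be smooth away from the poles, with $\phi,\nabla\phi\in L^2(p)$. Then $\phi\sqrt p\in H^1(\T^d)$ and
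\begin{equation}\label{eq:ground}
\int|\nabla(\phi\sqrt p)|^2+\frac14\int|\nabla W|^2\phi^2p\leq\int|\nabla\phi|^2p+\frac\theta2\int\phi^2p.
\end{equation}
Moreover, with $\bar\phi=\int\phi p$ and $\zeta=(\phi-\bar\phi)\sqrt p$,
\begin{equation}\label{eq:zeta}
\|\zeta\|_{H^1}^2+\int|\nabla W|^2\zeta^2\leq C\int|\nabla\phi|^2p.
\end{equation}
\end{lemma}
\begin{proof}
Let $\psi=\phi\sqrt p$, so that $\sqrt p\,\nabla\phi=\nabla\psi+\frac12\psi\nabla W$. Suppose first that $\phi$ is Lipschitz and vanishes near the poles. Squaring and integrating, we find that the cross term is $-\frac12\int\psi^2\Delta W\geq-\frac\theta2\int\psi^2$, which gives \eqref{eq:ground}. The general case follows by truncating the values of $\phi$ and then cutting off near the poles, because $p$ is bounded and points have zero $H^1$ capacity.

By \eqref{eq:ground} applied to $\phi-\bar\phi$, the bound \eqref{eq:zeta} reduces to $\|\zeta\|_2^2\leq C\int|\nabla\phi|^2p$. Suppose that this fails along a sequence $(W_n,p_n,\phi_n)$, normalized by
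\[
\int\phi_np_n=0,\qquad\int\phi_n^2p_n=1,\qquad\int|\nabla\phi_n|^2p_n\to0.
\]
The $W_n$ are bounded in $W^{1,1}$, and the $\phi_n\sqrt{p_n}$ are bounded in $H^1$ by \eqref{eq:ground}. Along a subsequence, $W_n\to W_\infty$ almost everywhere, $p_n\to p_\infty>0$ boundedly and almost everywhere, and $\phi_n\sqrt{p_n}$ converges in $L^2$ and almost everywhere. Write its limit as $\phi_\infty\sqrt{p_\infty}$. Then $\int\phi_\infty p_\infty=0$ and $\int\phi_\infty^2p_\infty=1$.

Let $\chi$ be smooth, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. For $L\geq1$,
\[
\int\big|\nabla\big(\chi(W_n/L)\arctan\phi_n\big)\big|\leq Ce^L\Big(\int|\nabla\phi_n|^2p_n\Big)^{1/2}+\frac CL\|\nabla W_n\|_1.
\]
Let $n\to\infty$ and then $L\to\infty$. By lower semicontinuity of the total variation, $\arctan\phi_\infty$ is constant. This contradicts the normalization of $\phi_\infty$.
\end{proof}

\begin{lemma}\label{lem:one}
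Let $q$ be a probability density that is smooth and strictly positive away from the poles, and suppose that $\iota=\int|\nabla\log(q/p)|^2q$ is finite. Then
\begin{align}
H(q\,|\,p)&\leq C\min\{\iota,(1+\iota)^{3/4}\},\label{eq:oneLSI}\\
[\sqrt q\,]^2&\leq C(\iota+\|h\|_*^2),\label{eq:onereg}\\
\|q-1\|_2&\leq C(\|h\|_*+\sqrt\iota+\iota).\label{eq:oneL2}
\end{align}
Moreover, for every $m\neq0$,
\begin{equation}\label{eq:oneIBP}
\bigg|\int\nabla e_m\cdot\nabla\log\frac qp\;q-\ka_m\big(\hat q(m)+\theta\hat h(m)\big)\bigg|\leq C|m|^2\big(\|h\|_*^2+\|h\|_*^{1/3}\sqrt\iota+\iota\big).
\end{equation}
\end{lemma}
\begin{proof}
Apply Lemma \ref{lem:poinc} to $\phi=\sqrt{q/p}$, for which $4\int|\nabla\phi|^2p=\iota$. We have $\sqrt q=\bar\phi\sqrt p+\zeta$ and $\bar\phi^2+\|\zeta\|_2^2=1$. Hence
\begin{equation}\label{eq:qp}
q-p=2\bar\phi\sqrt p\,\zeta+\zeta^2-\|\zeta\|_2^2\,p,\qquad\|\zeta\|_6^2\leq C\|\zeta\|_{H^1}^2\leq C\iota.
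\end{equation}
Since $W\geq-C$, we have $|e^{-W}-1|\leq C|W|$ and $|e^{-W}-1+W|\leq CW^2$, and $e^{-W/2}$ is a Lipschitz function of $W$. Therefore
\begin{equation}\label{eq:p}
\|p-1\|_2+[\sqrt p\,]\leq C\|h\|_*,\qquad\|p-1+W\|_1\leq C\|h\|_*^2.
\end{equation}
The bounds \eqref{eq:onereg} and \eqref{eq:oneL2} follow from \eqref{eq:qp} and \eqref{eq:p}.

Rothaus's lemma \cite[Lemma 5.1.4]{BGL14} bounds the entropy of $\phi^2$ under $p$ by that of $(\phi-\bar\phi)^2$ plus twice the variance of $\phi$. Together with Jensen's inequality and $-\log p\leq W+C$, it gives
\[
H(q\,|\,p)\leq\int\zeta^2\log\frac{\zeta^2}{p\|\zeta\|_2^2}+2\|\zeta\|_2^2\leq C(1+\|W\|_2)\|\zeta\|_4^2\leq C\iota.
\]
Also $H(q\,|\,p)\leq\log\|q\|_2^2+\|W\|_2\|q\|_2+C\leq C\|q\|_2$. The Gagliardo--Nirenberg inequality and \eqref{eq:ground} give $\|q\|_2\leq C\|\sqrt q\|_{H^1}^{3/2}\leq C(1+\iota)^{3/4}$. This proves \eqref{eq:oneLSI}.

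Finally, $p,q\in W^{1,1}$ and $\nabla p+p\nabla W=0$, so the integral in \eqref{eq:oneIBP} equals
\[
\int\nabla e_m\cdot(\nabla q+q\nabla W)=\ka_m\big(\hat q(m)-\hat p(m)\big)+\int(q-p)\nabla e_m\cdot\nabla W.
\]
By \eqref{eq:p}, $\hat p(m)=-\theta\hat h(m)+O(\|h\|_*^2)$. By \eqref{eq:qp}, \eqref{eq:zeta} and Lemma \ref{lem:hk},
\[
\int|q-p||\nabla W|\leq C\|\zeta\|_6\|\nabla W\|_{6/5}+\|\zeta\|_2\|\zeta\nabla W\|_2+C\|\zeta\|_2^2\|\nabla W\|_1\leq C\big(\|h\|_*^{1/3}\sqrt\iota+\iota\big).\qedhere
\]
\end{proof}

The last lemma of this section says that the entropy of a regular density that is weakly close to $1$ is nearly a quadratic function of its low modes.

\begin{lemma}\label{lem:quad}
Let $r$ be a probability density on $\T^d$ with $A=\|\sqrt r-1\|_*<\infty$. Then $A\leq C[\sqrt r\,]$ and $\|r-1\|_1\leq2A$. For $M\geq1$, the remainder
\[
\mathcal R_M(r)=\Ent(r)-\frac12\sum_{0<|m|\leq M}|\hat r(m)|^2
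\]
satisfies $|\mathcal R_M(r)|\leq CM^3\min\{A,A^2\}$. If also $\|\g*r\|_2\leq\sigma\leq1$, then
\begin{equation}\label{eq:quad}
|\mathcal R_M(r)|\leq C\big(M^{-1/2}+M^3\sigma^{1/108}\big)A^2.
\end{equation}
\end{lemma}
\begin{proof}
Let $\eta=\sqrt r-1$ and $b=\|\eta\|_2\leq\min\{A,\sqrt2\}$. We have $b^2=2(1-\int\sqrt r)\leq2(1-(\int\sqrt r)^2)$, which is twice the variance of $\sqrt r$. Hence $A\leq C[\sqrt r\,]$. Cauchy--Schwarz gives $\|r-1\|_1\leq2b$.

Pointwise, $|r\log r-r+1-2\eta^2|\leq C|\eta|^{13/6}$. By H\"older's inequality and the embedding $H^{1/4}\subset L^{12/5}$,
\[
|\Ent(r)-2b^2|\leq C\|\eta\|_{12/5}\|\eta\|_2^{7/6}\leq CAb^{7/6}.
\]
Let $\Pi$ be the projection onto the frequencies $|m|\leq M$. Since $r-1=2\eta+\eta^2$ and $\|\Pi(\eta^2)\|_2\leq CM^{3/2}b^2$, the quantities $\frac12\|\Pi(r-1)\|_2^2$ and $2\|\Pi\eta\|_2^2$ differ by at most $CM^3b^3$. Therefore
\begin{equation}\label{eq:quad1}
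|\mathcal R_M(r)|\leq2\|\eta-\Pi\eta\|_2^2+CM^3Ab^{7/6}.
\end{equation}
This gives the first bound on $\mathcal R_M(r)$.

For \eqref{eq:quad}, note that $\|r-r(\cdot-y)\|_1\leq2\|\eta-\eta(\cdot-y)\|_2\leq C|y|^{1/4}A$ and $r-1=-\Delta(\g*r)$. With $\ell=\sigma^{4/9}$,
\[
b^2\leq\|r-1\|_1\leq\|r-\Gamma_{\ell^2}*r\|_1+\|\Gamma_{\ell^2}*r-1\|_2\leq C\ell^{1/4}A+C\ell^{-2}\sigma\leq C\sigma^{1/9}(1+A).
\]
Hence $b^{7/6}\leq C\sigma^{1/108}\,b\,(1+A)^{1/12}\leq C\sigma^{1/108}A$. Insert this and $\|\eta-\Pi\eta\|_2^2\leq M^{-1/2}A^2$ into \eqref{eq:quad1}.
\end{proof}

\section{Entropy production inequalities}\label{sec:EEP}

In this section, $f$ is admissible and $\E=\E_f$. We write $\E_k$ for the conditional expectation given $x_1,\dots,x_k$, and $r_k$ for the conditional density of $x_{k+1}$. By symmetry, $r_k$ is also the conditional density of each $x_j$ with $j>k$. Set $q=r_{N-1}$, so that $r_k=\E_kq$.

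Lemma \ref{lem:one} applies to $q$ almost surely, with $\iota=\E_{N-1}|v_N|^2$. By symmetry and the chain rule for entropy,
\begin{equation}\label{eq:chain}
\E\iota=\frac{I(f)}N,\qquad\Ent(f)=\sum_{k=0}^{N-1}\E\Ent(r_k),\qquad\E U_N=\frac{\theta N}2\,\E\int h_{N-1}\,q.
\end{equation}
We measure errors in terms of the finite quantity
\[
\K(f)=1+I(f)+N\E X^2.
\]
We also write $S_k(m)=\frac1N\sum_{j\leq k}e_m(x_j)$, so that $\theta\hat h_k(m)=w_mS_k(m)$.

\subsection{Inequalities valid far from equilibrium}

\begin{prop}\label{prop:global}
Every admissible $f$ satisfies
\begin{equation}\label{eq:global}
H(f)\leq CN\big(1+I(f)/N\big)^{3/4},\qquad H(f)\leq CI(f)+CN^{1/3}.
\end{equation}
Moreover, for every $M\geq1$,
\begin{equation}\label{eq:Usplit}
\E U_N=\frac12\sum_{0<|m|\leq M}w_m\big(N\E|S_N(m)|^2-1\big)+O\big(M^{-1/4}\K(f)\big),
\end{equation}
and
\begin{equation}\label{eq:K}
\K(f)\leq C\big(1+H(f)+I(f)\big).
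\end{equation}
\end{prop}
\begin{proof}
We have $H(q\,|\,p)=\Ent(q)+\int Wq+\log\int e^{-W}$, and the last term is nonnegative. By convexity, $\E\Ent(r_k)\leq\E\Ent(q)$. So \eqref{eq:chain} and \eqref{eq:Ulower} give
\[
N\,\E H(q\,|\,p)\geq\Ent(f)+2\E U_N\geq H(f)-CN^{1/3}.
\]
Now \eqref{eq:global} follows from \eqref{eq:oneLSI} and Jensen's inequality.

The sum in \eqref{eq:Usplit} is exactly the contribution of the frequencies $|m|\leq M$ of $\g$ to $\E U_N$. By symmetry, the remainder is $\frac{\theta N}2\E\int(h_{N-1}-\Pi h_{N-1})(q-1)$, where $\Pi$ projects onto these frequencies. By \eqref{eq:oneL2} and $X\leq C$, its absolute value is at most
\[
CNM^{-1/4}\,\E\big[X(X+\sqrt\iota+\iota)\big]\leq CM^{-1/4}\K(f).
\]

Finally, \eqref{eq:HI}, \eqref{eq:Usplit} and $\log Z_N\geq0$ give $\Ent(f)\leq H(f)+CM^3+CM^{-1/4}\K(f)$. By \eqref{eq:Xent}, $\K(f)\leq C(1+I(f)+\Ent(f))$. Taking $M$ to be a large constant, we obtain \eqref{eq:K}.
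\end{proof}

\subsection{The sharp inequality near equilibrium}\label{ssec:sharp}
By \eqref{eq:Ulower} and Lemma \ref{lem:hk}, we can fix a constant $C_0\geq1$ such that
\begin{equation}\label{eq:C0}
P_N(X>C_0N^{-1/3})\leq N^{-4}\qquad\text{for all }N\geq2.
\end{equation}

\begin{prop}\label{prop:sharp}
There is $\delta_0>0$, depending only on $d$ and $\theta$, with the following property. If $f$ is admissible and
\begin{equation}\label{eq:conc}
C_0N^{-1/3}\leq\delta\leq\delta_0,\qquad\Pb_f(X>\delta)\leq N^{-4},
\end{equation}
then
\begin{equation}\label{eq:sharp}
I(f)\geq2\la H(f)-C\delta^{1/4000}\big(1+H(f)\big).
\end{equation}
\end{prop}

We make no attempt to optimize the exponent. For the rest of this section, assume \eqref{eq:conc} with $\delta_0$ small, write $\K=\K(f)$, and set
\[
M=\delta^{-1/1000},\qquad\vep=M^{-1/4}=\delta^{1/4000},\qquad n=\lceil\sqrt\delta N\rceil.
\]
These choices ensure that
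\begin{equation}\label{eq:params}
N^{-1}\leq\delta^3,\qquad n/N\leq2\sqrt\delta,\qquad M^3\delta^{1/216}\leq\vep,\qquad M^7\sqrt\delta\leq\vep^2.
\end{equation}
From now on, sums over $m$ run over $0<|m|\leq M$. We call an index $k\in\{0,\dots,N-1\}$ \emph{early} if $k<N-n$, and \emph{late} otherwise.

We first record two facts about the densities $r_k$. Let $A_k=\|\sqrt{r_k}-1\|_*$. The function $(a,b)\mapsto(\sqrt a-\sqrt b)^2$ is convex, so $[\sqrt{r_k}\,]^2\leq\E_k[\sqrt q\,]^2$. Lemma \ref{lem:quad} and \eqref{eq:onereg} then give
\begin{equation}\label{eq:Ak}
\E A_k^2\leq C\K/N\qquad\text{for all }k.
\end{equation}
Next, let $G_k$ be the event that $\E_k\mathbf 1_{X>\delta}\leq N^{-1}$. By Markov's inequality, $\Pb_f(G_k^c)\leq N^{-3}$. Symmetry gives $\g*r_k=\frac N{N-k}\E_k(h_N-h_k)$. Since $X\leq C$, it follows that
\begin{equation}\label{eq:Gk}
\|h_k\|_*^2\leq\E_kX^2\leq C\delta^2,\qquad\|\g*r_k\|_2\leq C\sqrt\delta\qquad\text{on }G_k\text{, for early }k.
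\end{equation}

Define
\begin{equation}\label{eq:zk}
\rho_k=1-\frac kN,\qquad a_k(m)=\frac{w_m}{1+w_m\rho_k},\qquad z_k(m)=\hat r_k(m)+a_{k+1}(m)S_k(m),
\end{equation}
and
\[
\mathcal Q(f)=\frac12\sum_{k=0}^{N-1}\sum_m\E|z_k(m)|^2.
\]

\begin{lemma}\label{lem:expand}
There is a number $c_{N,M}$, independent of $f$, such that
\[
\Ent(f)+\E U_N=c_{N,M}+\mathcal Q(f)+O(\vep\K).
\]
\end{lemma}
\begin{proof}
Apply Lemma \ref{lem:quad} to each $r_k$. For early $k$ on $G_k$, we use \eqref{eq:quad} with $\sigma=C\sqrt\delta$. For early $k$ on $G_k^c$, we use the bound $CM^3A_k$ and Cauchy--Schwarz. For late $k$, we use the bound $CM^3A_k^2$. By \eqref{eq:Ak} and \eqref{eq:params},
\[
\sum_{k=0}^{N-1}\E|\mathcal R_M(r_k)|\leq C\big(M^{-1/2}+M^3\delta^{1/216}\big)\K+C\frac{M^3}N\sqrt\K+CM^3\frac nN\K\leq C\vep\K.
\]
Together with \eqref{eq:chain} and \eqref{eq:Usplit}, this gives
\begin{equation}\label{eq:expand1}
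\Ent(f)+\E U_N=\frac12\sum_m\bigg(\sum_{k=0}^{N-1}\E|\hat r_k(m)|^2+Nw_m\E|S_N(m)|^2-w_m\bigg)+O(\vep\K).
\end{equation}

Fix $m$ and drop it from the notation. We have
\[
\E_k|S_{k+1}|^2=|S_k|^2+\frac2N\operatorname{Re}\big(\overline{S_k}\,\hat r_k\big)+\frac1{N^2},\qquad a_{k+1}-a_k=\frac{a_ka_{k+1}}N.
\]
Hence $V_k=Na_k|S_k|^2$ satisfies
\[
|\hat r_k|^2+\E_kV_{k+1}-V_k=|z_k|^2+\frac{a_{k+1}}N-\frac{a_ka_{k+1}^2}N|S_k|^2.
\]
Take expectations and sum over $k$, using $V_0=0$ and $V_N=Nw|S_N|^2$. Since $a_k\leq w\leq C$, the last terms contribute in total at most
\[
\frac CN\sum_{k=0}^{N-1}\E\sum_m|w_mS_k(m)|^2\leq C\E X^2\leq C\K/N.
\]
The claim now follows from \eqref{eq:expand1}, with $c_{N,M}=\frac12\sum_m\big(\frac1N\sum_{k=1}^Na_k(m)-w_m\big)$.
\end{proof}

\begin{lemma}\label{lem:Q}
We have $\mathcal Q(f)\leq\frac1{2\la}I(f)+C\vep\K$.
\end{lemma}
\begin{proof}
\emph{Step 1: negligible terms.} For late $k$, we have $\sum_m|z_k(m)|^2\leq CM^3A_k^2+CX^2$. By \eqref{eq:Ak}, the late indices contribute at most $CM^3\frac nN\K$ to $\mathcal Q(f)$.

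Now let $k$ be early, and set $\iota_k=\E_k\iota=\E_k|v_N|^2$. Since $|z_k(m)|\leq C$, the events $G_k^c$ contribute at most $CM^3N^{-2}$ in total. On $G_k\cap\{\iota_k>\sqrt\delta\}$, the bounds \eqref{eq:Gk} give
\[
\sum_m|z_k(m)|^2\leq CM^4\|\g*r_k\|_2^2+C\|h_k\|_2^2\leq CM^4\delta\leq CM^4\sqrt\delta\,\iota_k,
\]
so these events contribute at most $CM^4\sqrt\delta\,I(f)$. All three contributions are $O(\vep\K)$. It remains to treat early $k$ on the event $G_k'=G_k\cap\{\iota_k\leq\sqrt\delta\}$.

\emph{Step 2: integration by parts.} By symmetry, $\E_kS_{N-1}(m)=S_k(m)+\rho_{k+1}\hat r_k(m)$. Therefore
\[
\E_k\big(\hat q(m)+\theta\hat h_{N-1}(m)\big)=(1+w_m\rho_{k+1})z_k(m).
\]
The integral in \eqref{eq:oneIBP} is $\E_{N-1}[\nabla e_m(x_N)\cdot v_N]$. Apply $\E_k$ to that inequality. On $G_k'$, by Cauchy--Schwarz and \eqref{eq:Gk},
\begin{align}
\big|\E_k[\nabla e_m(x_N)\cdot v_N]-\ka_m(1+w_m\rho_{k+1})z_k(m)\big|^2&\leq CM^4\Big((\E_kX^2)^2+(\E_kX^2)^{1/3}\iota_k+\iota_k^2\Big)\notag\\
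&\leq CM^4\sqrt\delta\,\big(\E_kX^2+\iota_k\big).\label{eq:IBPk}
\end{align}

Introduce the random variables
\[
J_m=\mathbf 1_{X\leq\delta}\,\frac1n\sum_{j>N-n}\nabla e_m(x_j)\cdot v_j,
\]
which do not depend on $k$. Given $x_1,\dots,x_k$, the pairs $(x_j,v_j)$ with $j>N-n$ all have the same law. Hence, on $G_k$,
\[
\big|\E_k[\nabla e_m(x_N)\cdot v_N]-\E_kJ_m\big|^2\leq CM^2\iota_k\,\E_k\mathbf 1_{X>\delta}\leq CM^2\iota_k/N.
\]
Combine this with \eqref{eq:IBPk}, Young's inequality and Jensen's inequality. On $G_k'$, we obtain
\[
|z_k(m)|^2\leq\frac{(1+\vep)\,\E_k|J_m|^2}{\ka_m^2(1+w_m\rho_{k+1})^2}+\frac{CM^4\sqrt\delta}\vep\big(\E_kX^2+\iota_k\big).
\]
After taking expectations and summing over $k$ and $m$, the last term gives $CM^7\sqrt\delta\,\vep^{-1}\K\leq C\vep\K$. For the first term, $\rho_{k+1}\geq1/N$ when $k$ is early, so
\[
\sum_{k\text{ early}}\frac1{(1+w_m\rho_{k+1})^2}\leq N\int_0^1\frac{d\rho}{(1+w_m\rho)^2}=\frac N{1+w_m}.
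\]
Since $\ka_m(1+w_m)\geq\la$, we have shown that
\begin{equation}\label{eq:QJ}
\mathcal Q(f)\leq\frac{(1+\vep)N}{2\la}\,\E\sum_m\frac{|J_m|^2}{\ka_m}+C\vep\K.
\end{equation}

\emph{Step 3: Bessel's inequality.} Fix a configuration with $X\leq\delta$. The measure $\nu=\frac1n\sum_{j>N-n}\delta_{x_j}$ satisfies
\[
\|\g*\nu\|_2=\frac Nn\|h_N-h_{N-n}\|_2\leq2\sqrt\delta.
\]
Given complex numbers $\gamma_m$ with $\sum_m|\gamma_m|^2=1$, let $\Phi=\sum_m\gamma_m\ka_m^{-1/2}\nabla e_m$. Then $\|\Phi\|_2=1$ and $\|\Phi\|_\infty\leq CM^{3/2}$, and $|\Phi|^2$ has frequencies at most $2M$. Thus
\[
\int|\Phi|^2d\nu=1-\int(\g*\nu)\,\Delta|\Phi|^2\leq1+CM^{7/2}\sqrt\delta\leq1+C\vep.
\]
By Cauchy--Schwarz,
\[
\bigg|\sum_m\frac{\gamma_mJ_m}{\sqrt{\ka_m}}\bigg|^2=\bigg|\frac1n\sum_{j>N-n}\Phi(x_j)\cdot v_j\bigg|^2\leq\frac{1+C\vep}n\sum_{j>N-n}|v_j|^2.
\]
Take the supremum over $(\gamma_m)$ and then the expectation. This gives $\E\sum_m|J_m|^2/\ka_m\leq(1+C\vep)I(f)/N$, and \eqref{eq:QJ} finishes the proof.
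\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:sharp}]
The density $P_N$ is admissible and satisfies \eqref{eq:conc} by \eqref{eq:C0}. Moreover, $\K(P_N)\leq C$ by \eqref{eq:K}, and $\mathcal Q(P_N)\geq0$. So Lemma \ref{lem:expand}, applied to $P_N$, gives
\[
-\log Z_N=\Ent(P_N)+\E_{P_N}U_N\geq c_{N,M}-C\vep.
\]
Now apply Lemmas \ref{lem:expand} and \ref{lem:Q} to $f$. The number $c_{N,M}$ cancels, and by \eqref{eq:K},
\[
H(f)\leq\mathcal Q(f)+C\vep\K(f)\leq\frac{I(f)}{2\la}+C\vep\big(1+H(f)+I(f)\big).
\]
Solving for $I(f)$ yields \eqref{eq:sharp}.
\end{proof}

\section{Gronwall argument}\label{sec:Gron}

We write $H(t)=H(f_N^t)$, which is nonincreasing in $t$, and $Y^t=Y(\ux_N^t)$.

\subsection{The upper bound}
We first show that the hypothesis \eqref{eq:conc} holds after a bounded time.

\begin{lemma}\label{lem:apriori}
For every initial law, $R(t)=\log\int(u^t)^2dP_N$ satisfies $R(t)\leq CN(1+t^{-3})$ for $t>0$. Moreover, for $t\geq1$,
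\begin{equation}\label{eq:deltat}
\Pb_{f_N^t}(X>\delta_t)\leq N^{-4},\qquad\text{where }\delta_t=C_1\big(e^{-ct}+N^{-1/3}\big)
\end{equation}
and $C_1\geq C_0$ depends only on $d$ and $\theta$.
\end{lemma}
\begin{proof}
Since the $L^2$ norm is convex, it suffices to bound $R$ for deterministic initial data. Consider the probability density $\tilde f=e^{-R}(u^t)^2P_N$. By \eqref{eq:diss}, it is admissible and $I(\tilde f)=-2R'$. Jensen's inequality and $\int u^tdP_N=1$ give $\E_{\tilde f}\log u^t\geq-\log\E_{\tilde f}(1/u^t)=R$. Hence
\[
H(\tilde f)=2\E_{\tilde f}\log u^t-R\geq R.
\]

The first inequality in \eqref{eq:global} now shows that $y=R/N$ satisfies $y'\leq-cy^{4/3}$ whenever $y\geq C$. So $y\leq C(1+t^{-3})$. The second inequality in \eqref{eq:global} gives $R\leq-CR'+CN^{1/3}$. So, for a suitable $c>0$,
\[
R(t)\leq CNe^{-2ct}+CN^{1/3}\qquad\text{for }t\geq1.
\]
By Cauchy--Schwarz, \eqref{eq:Ulower} and Lemma \ref{lem:hk},
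\[
\Pb_{f_N^t}(X>\delta)^2\leq e^{R(t)}P_N(X>\delta)\leq2\exp\big(CNe^{-2ct}+CN^{1/3}-N\delta^2/C\big).
\]
This implies \eqref{eq:deltat} if $C_1$ is large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:entropy} and of \eqref{eq:upper}]
By Jensen's inequality and Lemma \ref{lem:apriori}, $H(t)\leq R(t)\leq CN$ for $t\geq1$. We may therefore assume that $N$ exceeds a large constant. Choose a constant $T_0\geq1$ such that $\delta_t\leq\delta_0$ for $t\geq T_0$. Proposition \ref{prop:sharp} and \eqref{eq:diss} give, for almost every $t\geq T_0$,
\[
H'(t)\leq-2\la H(t)+C\big(e^{-ct}+N^{-c}\big)\big(1+H(t)\big),
\]
where we may take $c\leq1$. By Gronwall's lemma, for $T_0\leq T\leq t\leq\log N$,
\begin{equation}\label{eq:Gron}
H(t)\leq\exp\big(Ce^{-cT}+CN^{-c}\log N\big)\Big(e^{-2\la(t-T)}H(T)+Ce^{-ct}+CN^{-c}\Big).
\end{equation}
Take $T=T_0$. Considering the cases $t\leq t_N$ and $t\geq t_N$ separately, we see that $e^{-ct}\leq Ne^{-2\la t}+N^{-c/2\la}$. This proves \eqref{eq:entropy} for $1\leq t\leq\log N$. For larger $t$, use $H(t)\leq H(\log N)$.

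Since $Ne^{-2\la(t_N+s)}=e^{-2\la s}$, Pinsker's inequality gives \eqref{eq:upper} when $t_N\geq1$. For the finitely many other $N$, it holds after enlarging $C$.
\end{proof}

\subsection{The lower bound}
By It\^o's formula and Lemma \ref{lem:comm}, for $0\leq T\leq t$,
\begin{equation}\label{eq:Duh}
Y^t=e^{-\la(t-T)}Y^T+\int_T^te^{-\la(t-r)}d\mathcal M^r+\mathcal E_{T,t}.
\end{equation}
Here $\mathcal M$ is a continuous martingale with brackets
\begin{equation}\label{eq:bracket}
d\langle\mathcal M_j,\mathcal M_l\rangle^t=2\Big(\int\nabla\varphi_j\cdot\nabla\varphi_l\,d\mu_N^t\Big)dt,
\end{equation}
so the stochastic integral in \eqref{eq:Duh} has second moment at most $C$. By \eqref{eq:HI} and \eqref{eq:Ulower}, we have $\E_fU_N\leq H(f)$. Hence the error satisfies
\begin{equation}\label{eq:Err}
\E|\mathcal E_{T,t}|\leq CN^{-1/2}\int_T^te^{-\la(t-r)}H(r)\,dr+CN^{-1/6}.
\end{equation}

\begin{proof}[Proof of \eqref{eq:lower}]
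We may assume that $N$ is large, since otherwise $s\leq C$ and the claim holds after enlarging $C$. By convexity of the total variation distance, it suffices to find one initial law that satisfies the bound.

Take $f_N^0=(1+b\varphi_1)^{\otimes N}$ with $b=\frac12e^{-\la s/2}$. By \eqref{eq:HI} and \eqref{eq:Ulower}, $H(0)\leq CNb^2+CN^{1/3}$. The monotonicity of $H$ and \eqref{eq:Gron} with $T=T_0$ give
\[
H(r)\leq CNb^2e^{-2\la r}+CN^{1/3}\qquad\text{for }0\leq r\leq t_N.
\]
The vector $Y^0$ has mean $b\sqrt N\,\mathbf e$, where $\mathbf e=(1,0,\dots,0)$, and variance at most $C$. At time $t=t_N-s$, we have $\sqrt Ne^{-\la t}=e^{\la s}$. So \eqref{eq:Duh} and \eqref{eq:Err} with $T=0$ give
\[
\E\big|Y^t-\tfrac12e^{\la s/2}\mathbf e\big|\leq C\big(1+b^2e^{\la s}\big)\leq C.
\]
On the other hand, $\E_{P_N}|Y|^2\leq C\K(P_N)\leq C$. By Markov's inequality, the event $\{|Y|\geq\frac14e^{\la s/2}\}$ has probability at least $1-Ce^{-\la s/2}$ under $f_N^t$, and at most $Ce^{-\la s/2}$ under $P_N$. This proves \eqref{eq:lower} and completes the proof of Theorem \ref{thm:cutoff}.
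\end{proof}

\subsection{The limiting profile}
In this subsection, constants may also depend on $\mu^0$ and $s$. We use the following known result on a fixed time interval \cite{BJW19,CRS25}. If $\mu^0$ is smooth and strictly positive, then \eqref{eq:MF} has a global smooth, strictly positive solution. If $f_N^0=(\mu^0)^{\otimes N}$, then for each fixed $T$,
\begin{equation}\label{eq:POC}
\frac1NH\big(f_N^T\,\big|\,(\mu^T)^{\otimes N}\big)\to0,\qquad\E_{f_N^T}\iint_{x\neq y}\g(x-y)\,d(\mu_N-\mu^T)^{\otimes2}\to0.
\end{equation}
The result is stated for solutions of the forward equation that satisfy the entropy dissipation inequality, which $f_N^t$ does by \eqref{eq:diss}. Expanding both expressions in \eqref{eq:POC} and using \eqref{eq:Ulower}, we obtain
\begin{equation}\label{eq:POC2}
\frac{H(T)}N\to\mathcal F(\mu^T):=\Ent(\mu^T)+\frac\theta2\int(\g*\mu^T)\mu^T,\qquad\frac{\E Y^T}{\sqrt N}\to\int\varphi\,\mu^T.
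\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:profile}]
Set $\varsigma^2=4\pi^2/\la$.

\emph{Step 1: the mean-field solution.} Equation \eqref{eq:MF} can be written as
\[
\partial_t\mu=\Delta\mu+\theta\nabla\mu\cdot\nabla\g*\mu-\theta\mu(\mu-1).
\]
Comparison with the logistic equation shows that $\omega=\mu-1$ satisfies $\|\omega^t\|_\infty\leq Ce^{-\theta t}$. Next,
\[
\frac d{dt}\|\omega\|_2^2=-2\|\nabla\omega\|_2^2-2\theta\|\omega\|_2^2-\theta\int\omega^3,
\]
so $\|\omega^t\|_2\leq Ce^{-\la t}$. Hence $\|\omega\nabla\g*\omega\|_2\leq Ce^{-(\la+\theta)t}$. Duhamel's formula for $\partial_t\omega=(\Delta-\theta)\omega+\theta\dv(\omega\nabla\g*\omega)$ now shows that $e^{\la t}\omega^t\to\alpha\cdot\varphi$ in $L^2$, for some $\alpha\in\R^{2d}$. Thus $A(\mu^0)=|\alpha|$, and
\begin{equation}\label{eq:PDElim}
e^{\la T}\int\varphi\,\mu^T\to\alpha,\qquad e^{2\la T}\mathcal F(\mu^T)\to\frac{|\alpha|^2}{2\varsigma^2}\qquad\text{as }T\to\infty.
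\end{equation}

\emph{Step 2: the law of $Y$ at equilibrium.} Apply \eqref{eq:Duh} to the stationary process on a fixed interval $[0,t]$. The error is $O(N^{-1/6})$ in $L^1$. By \eqref{eq:C0}, the brackets \eqref{eq:bracket} converge to $8\pi^2\delta_{jl}\,dt$ in probability. Use the martingale central limit theorem, and then let $t\to\infty$. This shows that the law of $Y$ under $P_N$ converges to the centered Gaussian with covariance $\varsigma^2\mathrm{Id}$.

For $\xi\in\R^{2d}$, let $Q_\xi$ be the probability density proportional to $e^{\xi\cdot Y}P_N$. It is admissible, with $I(Q_\xi)\leq C|\xi|^2$. By \eqref{eq:K},
\[
\log\E_{P_N}e^{\xi\cdot Y}=\xi\cdot\E_{Q_\xi}Y-H(Q_\xi)\leq C|\xi|\big(1+|\xi|^2+H(Q_\xi)\big)^{1/2}-H(Q_\xi)\leq C(1+|\xi|^2).
\]
So $e^{\xi\cdot Y}$ is uniformly integrable under $P_N$, and
\begin{equation}\label{eq:tilt}
\log\E_{P_N}e^{\xi\cdot Y}\to\frac{\varsigma^2|\xi|^2}2,\qquad\TV(Q_\xi,P_N)\to\erf\Big(\frac{\varsigma|\xi|}{2\sqrt2}\Big).
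\end{equation}
The last expression is the distance between two Gaussians with covariance $\varsigma^2\mathrm{Id}$ whose means differ by $\varsigma^2\xi$.

\emph{Step 3: conclusion.} Let $t=t_N+s$ and $\beta=e^{-\la s}\alpha$. In \eqref{eq:Gron}, let $N\to\infty$ and then $T\to\infty$. By \eqref{eq:POC2} and \eqref{eq:PDElim},
\[
\limsup_{N\to\infty}H(t)\leq\frac{|\beta|^2}{2\varsigma^2}.
\]
For $T\geq1$, Theorem \ref{thm:entropy} and \eqref{eq:Err} give $\E|\mathcal E_{T,t}|\leq Ce^{-\la T}+CN^{-1/6}$. Taking the same limits in the expectation of \eqref{eq:Duh}, we find that $\E Y^t\to\beta$.

Choose $\xi=\beta/\varsigma^2$. Then
\[
H(f_N^t\,|\,Q_\xi)=H(t)-\xi\cdot\E Y^t+\log\E_{P_N}e^{\xi\cdot Y},
\]
and the upper limit of the right side is at most $(\frac12-1+\frac12)|\beta|^2/\varsigma^2=0$. By Pinsker's inequality, $\TV(f_N^t,Q_\xi)\to0$. The theorem now follows from \eqref{eq:tilt}, since $\varsigma|\xi|=\sqrt\la\,A(\mu^0)e^{-\la s}/2\pi$.
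\end{proof}

\end{document}
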